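\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\X{{\mathbb R^d}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\LL{{\mathcal L}}
\newcommand\K{{\mathcal K}}
\newcommand\I{{\mathcal I}}
\newcommand\La{\Lambda}
\newcommand\la{\lambda}
\newcommand\Ga{\Gamma}
\newcommand\ga{\gamma}
\newcommand\eps{\varepsilon}
\newcommand\one{{\mathbf 1}}
\newcommand\pair[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Ergodicity of the Glauber dynamics in continuum:\\ the optimal activity bound}
\author{Claude}
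\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the evolution of correlation functions for the Glauber dynamics in
continuum with activity $z$ and a pair potential $\phi\ge0$, assuming only that
$C_\phi=\int(1-e^{-\phi})\,dx$ is finite. Exponential convergence to the Gibbs
state is proved whenever the finite-volume dynamics have a uniform spectral gap,
in particular for $zC_\phi\le e$. The constant $e$ is shown to be optimal in
every dimension: arbitrarily close above it there are Gibbs states which break
the translation symmetry.
\end{abstract}

\section{Introduction}

In the Glauber dynamics in continuum each particle dies at rate one, and a new
particle appears at $x\in\X$ at rate $z\exp\{-\sum_{y\in\ga}\phi(x-y)\}$, where
$\ga$ is the present configuration. Gibbs states are reversible for this
dynamics. The non-equilibrium problem is to decide whether other initial states
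approach a Gibbs state, and how fast. In infinite volume these states are
typically singular with respect to the Gibbs state, so a spectral gap in $L^2$
does not by itself answer the question.

Let $\phi\ge0$ and $C_\phi=\int(1-e^{-\phi})\,dx<\infty$. Finkelshtein,
Kondratiev and Kutoviy \cite[Theorem 5.3]{FKK} proved that correlation functions
converge exponentially fast in a Ruelle-type norm, under smallness conditions
which include $zC_\phi<(2e)^{-1}$. Coupling methods give ergodicity of the
process for $zC_\phi<1$, see \cite{FFG,GK}. This is also the range of the
spectral gap in \cite{KL} and of the modified logarithmic Sobolev inequality in
\cite{DP}.

More is known about equilibrium and about finite volumes. Michelen and Perkins
\cite{MP1,MP2} proved uniqueness of the Gibbs state for $zC_\phi<e$, and then for
$z\Delta_\phi<e$, where $\Delta_\phi<C_\phi$ is a connective constant. They
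showed that their bound is tight for a recursion on tree-like spaces. Kuchukova,
Vempala and Zhang \cite{KVZ} obtained, for $z\Delta_\phi<e$, a spectral gap which
is uniform over finite volumes, and a mixing time linear in the volume. A
different, Fourier-analytic, condition for a gap is due to Kondratiev, Kuna and
Ohlerich \cite{KKO}. For exponentially decaying potentials, G\"obel, Jenssen,
Michelen, Pappik, Perkins and Schiller \cite{GJ} deduced from it uniqueness,
analyticity, spatial mixing and optimal mixing of block dynamics.

We prove here that a uniform finite-volume gap implies
\[
|k_t(\eta)-k_\mu(\eta)|\le M\,\|k_0\|_{\K_C}\,|\eta|\,C^{|\eta|}e^{-\kappa t}
\]
for the infinite-volume evolution of every state with a Ruelle bound
(Theorem~\ref{main}). Nothing is assumed about $\phi\ge0$ beyond
$C_\phi<\infty$. Thus exponential ergodicity holds in all the regimes just
listed, and in particular for $zC_\phi\le e$. In the same generality we obtain a
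modified logarithmic Sobolev inequality and uniqueness of the Gibbs state. We
then show that, in every dimension, $e$ cannot be replaced by a larger constant,
either for ergodicity or for uniqueness (Theorem~\ref{sharp}). We do not
determine the optimal rate $\kappa$.

Section~\ref{dyn} constructs the evolution for all $z$. In Section~\ref{infl} the
gap is converted into an integrable bound on the influence of one particle, in
the spirit of Sj\"ostrand's proof of Wiener's lemma \cite{Sj}. This yields the
entropy inequalities of Section~\ref{entr}. In Section~\ref{erg} we solve a
hierarchy of inequalities for local relative entropies. Local entropies were used
for spin systems in \cite{HS}, and such hierarchies were developed for
propagation of chaos in \cite{LL,LYZ}. For finite-range lattice systems, the
equivalence of a uniform gap and uniform ergodicity goes back to \cite{SZ}.
Section~\ref{non} combines the mean-field Kirkwood instability \cite{GrK} with a
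variant of Israel's variational method \cite{Is} for producing phase transitions.
For recent continuum phase transitions with partly attractive pair potentials see
\cite{HJLP,OA}.

\section{Basic facts and notation}

Let $\Ga$ and $\Ga_0$ be the spaces of locally finite and of finite
configurations in $\X$, $d\ge1$. We write $\ga_A=\ga\cap A$, and $\Ga_A$ for the
finite configurations in $A$. Finite configurations may have repeated points, so
that $\ga\cup x$ always has one point more than $\ga$. The symbol $|\cdot|$
denotes the cardinality of a configuration, the volume of a set and the maximum
norm of a vector. We put $\La_n=[-n,n]^d$. All sets and functions are Borel.

Let $\la=\sum_{n\ge0}(dx)^n/n!$ be the Lebesgue--Poisson measure on $\Ga_0$ and
$e_\la(u,\eta)=\prod_{x\in\eta}u(x)$. We use freely the identity
\[
\int\sum_{\xi\subset\eta}G(\xi,\eta\setminus\xi)\,d\la(\eta)
=\iint G(\xi,\eta)\,d\la(\xi)\,d\la(\eta).
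\]
For $C>0$ let $\LL_C=L^1(\Ga_0,C^{|\cdot|}d\la)$. Its dual with respect to
$\pair Gk=\int Gk\,d\la$ is the space $\K_C$ with the norm
$\|k\|_{\K_C}=\|C^{-|\cdot|}k\|_{L^\infty(\la)}$. Closed balls of $\K_C$ are
weak* compact and metrizable. A \emph{test function} is a bounded function on
$\Ga_0$ which vanishes outside $\{\eta\subset\La_n,\ |\eta|\le n\}$ for some $n$.

A \emph{state} is a probability measure $\nu$ on $\Ga$, and
$\nu(F)=\int F\,d\nu$. Its correlation function $k_\nu$ is defined by
$\nu\bigl(\sum_{\eta\Subset\ga}G(\eta)\bigr)=\pair G{k_\nu}$ for $G\ge0$, the sum
being over finite subconfigurations. If $k_\nu\in\K_C$ and $\La$ is bounded, the
law of $\ga_\La$ has the $\la$-density
\begin{equation}\label{dens}
\eta\mapsto\int_{\Ga_\La}(-1)^{|\xi|}k_\nu(\eta\cup\xi)\,d\la(\xi).
\end{equation}
Hence $k_\nu$ determines $\nu$. By \eqref{dens} and Kolmogorov's extension
theorem, a weak* limit in $\K_C$ of a bounded sequence of correlation functions
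is the correlation function of a state.

Fix $z>0$ and an even function $\phi:\X\to[0,\infty]$. We set
\[
f=1-e^{-\phi},\qquad f_x=f(x-\cdot),\qquad
V_x(\ga)=\prod_{y\in\ga}(1-f_x(y)),
\]
and assume throughout that $C_\phi=\int f\,dx<\infty$. We write $a=zC_\phi$.
A \emph{Gibbs state} is a state $\mu$ such that
\begin{equation}\label{GNZ}
\mu\Bigl(\sum_{x\in\ga}F(x,\ga\setminus x)\Bigr)
=\int z\,\mu\bigl(V_xF(x,\cdot)\bigr)\,dx,\qquad F\ge0.
\end{equation}
This is equivalent to the DLR equations \cite{NZ}, and it implies
$k_\mu\le z^{|\cdot|}$. If $k_\nu\in\K_C$, the measure $V_x\nu$ has the
correlation function $\hat V_xk_\nu$, where
\[
(\hat V_xk)(\eta)=V_x(\eta)\int e_\la(-f_x,\xi)\,k(\eta\cup\xi)\,d\la(\xi),
\qquad \|\hat V_xk\|_{\K_C}\le e^{CC_\phi}\|k\|_{\K_C}.
\]
For such states \eqref{GNZ} is therefore equivalent to the Kirkwood--Salsburg
equation
\begin{equation}\label{KS}
k(\eta\cup x)=z\,(\hat V_xk)(\eta).
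\end{equation}

A \emph{profile} is a function $\zeta:\X\to[0,z]$ with bounded support. Put
\[
q_\zeta(\eta)=e_\la(\zeta,\eta)\prod_{\{x,y\}\subset\eta}e^{-\phi(x-y)},\qquad
Z(\zeta)=\int q_\zeta\,d\la,\qquad \mu_\zeta=Z(\zeta)^{-1}q_\zeta\la .
\]
The state $\mu_\zeta$ satisfies \eqref{GNZ} and \eqref{KS} with $\zeta(x)$ in
place of $z$, and $V_x\mu_\zeta$ is a multiple of $\mu_{\zeta(1-f_x)}$. Under
$\mu_\zeta$, the conditional law of $\ga_{A^c}$ given $\ga_A$ is $\mu_{\zeta'}$
with the profile $\zeta'(x)=\zeta(x)\one_{A^c}(x)V_x(\ga_A)$. We always use this
version of the conditional law. Since $\phi\ge0$,
\begin{equation}\label{basic}
k_{\mu_\zeta}\le q_\zeta\le z^{|\cdot|},\qquad
Z(\zeta)\le Z(\zeta')\,e^{\int(\zeta-\zeta')dx}\ \text{ if }\zeta'\le\zeta,\qquad
\mu_\zeta(V_x)\ge e^{-a}.
\end{equation}

\begin{remark}\label{closed}
Integrated against a bounded function of $(\eta,x)$ with bounded support,
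\eqref{KS} takes the form $\pair Gk=0$. Here $G\in\LL_C$ depends continuously on
$z$ and on $f\in L^1$, and involves the activity only in a bounded set. Hence
all weak* limit points of the correlation functions of $\mu_{z\one_{\La_n}}$, and
of their averages over the translations by $v\in\La_n$, belong to Gibbs states.
The same holds for limit points of Gibbs states with parameters $z_n\to z$ and
$f_n\to f$ in $L^1$.
\end{remark}

For a bounded function $F$ on $\Ga_0$ let $D_xF(\ga)=F(\ga\cup x)-F(\ga)$. A
bounded integrable function $w$ is a \emph{majorant} of $F$ if
$|D_xF(\ga)|\le w(x)$ for all $x$ and $\ga$. The infimum of $\|w\|_1$ over all
majorants is denoted by $[F]$. For example, $f_x$ is a majorant of $V_x$.

\section{Non-equilibrium dynamics for arbitrary activity}\label{dyn}

For a profile $\zeta$ consider the operator
\[
(L_\zeta F)(\ga)=\sum_{x\in\ga}\bigl(F(\ga\setminus x)-F(\ga)\bigr)
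+\int\zeta(x)V_x(\ga)D_xF(\ga)\,dx .
\]
It generates a non-explosive jump process on $\Ga_0$. Particles are proposed by a
Poisson process of intensity $\zeta(x)\,dx\,dt$, are accepted with probability
$V_x(\ga)$, and have independent exponential lifetimes of mean one. Let
$P_t=P^\zeta_t$ be its semigroup. By \eqref{GNZ}, it is symmetric in
$L^2(\mu_\zeta)$, and its Dirichlet form on bounded functions is
\[
\mathcal E_\zeta(F)=\int u_F(x)^2dx,\qquad
u_F(x):=\bigl(\zeta(x)\,\mu_\zeta(V_x(D_xF)^2)\bigr)^{1/2}.
\]
We shall use the convolution semigroup of measures
\[
p_t=\delta_0+\sum_{n\ge1}\frac{(zt)^n}{n!}f^{*n}.
\]
The measure $p_t$ increases with $t$ and has mass $e^{at}$.

\begin{lemma}\label{grad}
Let $F$ be bounded. If $w$ is a majorant of $F$, then $e^{-t}p_t*w$ is a majorant
of $P_tF$. Moreover, the functions $u_t=u_{P_tF}$ satisfy
\begin{equation}\label{ut}
u_t\le e^{-t}u_0+z\int_0^te^{-(t-s)}f*u_s\,ds,\qquad u_t\le e^{-t}p_t*u_0 .
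\end{equation}
\end{lemma}

\begin{proof}
Since $V_y(\ga\cup x)=(1-f_x(y))V_y(\ga)$, we have
\[
D_xL_\zeta F=(L_{\zeta(1-f_x)}-1)D_xF-\int f_x(y)\zeta(y)V_yD_yF\,dy .
\]
With $P^x_t=P_t^{\zeta(1-f_x)}$, Duhamel's formula gives
\[
D_xP_tF=e^{-t}P^x_tD_xF-\int_0^te^{-(t-s)}\int f_x(y)\,
P^x_{t-s}\bigl(\zeta(y)V_yD_yP_sF\bigr)\,dy\,ds .
\]
The operators $P_t^x$ contract both the supremum norm and the norm of
$L^2(\zeta(x)V_x\mu_\zeta)$. In the latter norm $\zeta(y)V_yD_yP_sF$ is bounded by
$zu_s(y)$. This proves the first inequality in \eqref{ut}. The other two claims
follow by iteration, starting from $|D_yP_sF|\le2\|F\|_\infty$.
\end{proof}

Let $\eta\mapsto G^\zeta_{t,\eta}(\ga)$ be the correlation function of those
particles which are alive at time $t$ and were born after time $0$, for the
process started from $\ga$.

\begin{lemma}\label{new}
We have $0\le G^\zeta_{t,\eta}\le q_\zeta(\eta)$ and
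$[G^\zeta_{t,\eta}]\le|\eta|z^{|\eta|}C_\phi e^{at}$. Let $\nu$ be a state in a
bounded volume with correlation function $k_0\in\K_C$, $C\ge z$. Then the
correlation function $k_t$ of $\nu P_t$ satisfies
$\|k_t\|_{\K_C}\le\|k_0\|_{\K_C}$ and
\begin{equation}\label{old}
0\le k_t(\eta)-\nu(G^\zeta_{t,\eta})\le\|k_0\|_{\K_C}|\eta|C^{|\eta|}e^{-t}.
\end{equation}
\end{lemma}

\begin{proof}
Single out the oldest particle $x$ of $\eta$ and its age $r$. While $x$ is alive,
the other particles evolve with the profile $\zeta(1-f_x)$. Hence
$G^\zeta_{t,\emptyset}=1$ and
\begin{equation}\label{rec}
G^\zeta_{t,\eta}=\sum_{x\in\eta}\zeta(x)\int_0^te^{-r}
P^\zeta_{t-r}\bigl(V_x\,G^{\zeta(1-f_x)}_{r,\eta\setminus x}\bigr)\,dr ,
\end{equation}
which also fixes a version of $G^\zeta_{t,\eta}$. Let $n=|\eta|$ and
$\vartheta_t=1-e^{-t}$. Note that
$n\int_0^te^{-r}\vartheta_r^{n-1}dr=\vartheta_t^n$ and
$\zeta(x)q_{\zeta(1-f_x)}(\eta\setminus x)=q_\zeta(\eta)$. By induction and
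Lemma~\ref{grad}, $G^\zeta_{t,\eta}$ is at most $\vartheta_t^nq_\zeta(\eta)$ and
has the majorant $(z\vartheta_t)^np_t*\sum_{x\in\eta}f_x$.

Accepting all proposals only enlarges the configuration. Therefore
\[
k_t(\eta)\le\sum_{\xi\subset\eta}e^{-t|\xi|}k_0(\xi)(z\vartheta_t)^{n-|\xi|}
\le\|k_0\|_{\K_C}C^n .
\]
The terms with $\xi\ne\emptyset$ bound the contribution of the subconfigurations
which contain an initial particle. Their sum is at most
$\|k_0\|_{\K_C}C^n(1-\vartheta_t^n)$, and \eqref{old} follows.
\end{proof}

In infinite volume, correlation functions are governed by the operator
\[
(\hat L^*k)(\eta)=-|\eta|k(\eta)+z\sum_{x\in\eta}(\hat V_xk)(\eta\setminus x),
\]
see \cite{FKK}. By a \emph{solution in $\K_C$} we mean a bounded weak* continuous
family $(k_t)_{t\ge0}$ in $\K_C$ such that, for all test functions $G$,
\begin{equation}\label{cauchy}
\pair G{k_t}=\pair G{k_0}+\int_0^t\pair G{\hat L^*k_s}\,ds .
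\end{equation}
The orbits of the semigroup $\hat T^*(t)$ of \cite{FKK} are solutions. By
\eqref{KS}, every Gibbs state gives a constant solution. The uniqueness argument
below is Ovsyannikov's, which was applied to this model in \cite{FKKoz}.

\begin{proposition}\label{exist}
Let $C\ge z$ and let $k_0\in\K_C$ be the correlation function of a state $\nu$.
Then \eqref{cauchy} has a unique solution in $\K_C$, and each $k_t$ is the
correlation function of a state. If $\nu_n$ is the law of $\ga_{\La_n}$ under
$\nu$ and $\zeta_n=z\one_{\La_n}$, then the correlation functions $k_t^n$ of
$\nu_nP_t^{\zeta_n}$ converge weak* to $k_t$.
\end{proposition}

\begin{proof}
Let $c=1+\exp(eCC_\phi)$. For $C\le C'<C''\le eC$ we have
\[
\|\hat L^*k\|_{\K_{C''}}\le\frac{c}{\ln(C''/C')}\,\|k\|_{\K_{C'}} .
\]
Let $r_t$ be the difference of two solutions. Iterating \eqref{cauchy} through the
spaces with parameters $Ce^{j/n}$, $0\le j\le n$, we get
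\[
\|r_t\|_{\K_{eC}}\le\frac{(cnt)^n}{n!}\sup_s\|r_s\|_{\K_C}.
\]
Thus $r_t=0$ for $t<(ec)^{-1}$, and by repetition for all $t$.

By Lemma~\ref{new}, $\|k^n_t\|_{\K_C}\le\|k_0\|_{\K_C}$. Fix a test function $G$.
Dynkin's formula for $\ga\mapsto\sum_{\eta\subset\ga}G(\eta)$ shows that $k^n_t$
satisfies \eqref{cauchy} for this $G$ as soon as $G$ is supported in
$\Ga_{\La_n}$. So the functions $t\mapsto\pair G{k_t^n}$ are uniformly Lipschitz
for large $n$. The functional $k\mapsto\pair G{\hat L^*k}$ is given by an element
of $\LL_C$. By the Arzel\`a--Ascoli theorem, every subsequence of $(k^n_t)$ has a
further subsequence which converges weak*, for all $t$, to a solution. Uniqueness
completes the proof.
\end{proof}

\section{Spectral gap and influences}\label{infl}

The \emph{uniform gap} $g=g(z,\phi)$ is the largest number such that
\begin{equation}\label{gap}
g\Var_{\mu_\zeta}(F)\le\mathcal E_\zeta(F)
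\quad\text{for all profiles $\zeta$ and all bounded $F$.}
\end{equation}
The connective constant of \cite{MP2} is $\Delta_\phi=\inf_nv_n^{1/n}$, where,
with $x_0=0$ and the Euclidean norm $\|\cdot\|$,
\[
v_n=\int\prod_{j=1}^n\Bigl(f(x_j-x_{j-1})\prod_{i=0}^{j-2}
\bigl(1-f(x_j-x_i)\one_{\|x_j-x_i\|<\|x_{i+1}-x_i\|}\bigr)\Bigr)dx_1\cdots dx_n .
\]
We quote the known criteria for positivity of $g$.

\begin{lemma}\label{known}
We have $g>0$ in each of the following cases:
\begin{enumerate}
\item $z\Delta_\phi<e$ \textup{(\cite{KVZ})};
\item $z\sup(-\hat f\,)<1$, where $\hat f(p)=\int e^{ip\cdot x}f(x)\,dx$
\textup{(\cite{KKO}, see also \cite{GJ})}.
\end{enumerate}
\end{lemma}

As noted in \cite{MP2}, $\Delta_\phi<C_\phi$ whenever $C_\phi>0$. Indeed, keeping
in the inner products of $v_3$ only the factor with $i=0$, $j=3$, and using the
symmetry $x_1\leftrightarrow x_3$, we get
$v_3\le C_\phi^3-\frac12\|f*f\|_2^2$. Thus the first case contains the range
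$zC_\phi\le e$.

From now until Theorem~\ref{main} we assume that $g>0$. Constants and kernels may
depend on $d$, $z$ and $\phi$, but never on the profile.

\begin{lemma}\label{block}
There are $T,R>0$ and $m:\Z^d\to[0,\infty)$ with $\sum_lm(l)\le\frac12$ such that,
for the cubes $B_i=R(i+[0,1)^d)$, all profiles and all bounded $F$,
\[
\|u_{P_TF}\|_{L^2(B_i)}\le\sum_{j\in\Z^d}m(i-j)\,\|u_F\|_{L^2(B_j)},\qquad i\in\Z^d.
\]
\end{lemma}

\begin{proof}
Let $S=\bigcup_{|j-i|\le1}B_j$. Denote by $\E_S$, $\Var_S$, $\Cov_S$ the
conditional mean, variance and covariance under $\mu=\mu_\zeta$ given $\ga_{S^c}$,
and put $F'=\E_SF$. Applying \eqref{gap} to the conditional laws, we get
\begin{equation}\label{locP}
\mu\bigl((F-F')^2\bigr)=\mu(\Var_SF)\le g^{-1}\|u_F\|^2_{L^2(S)} .
\end{equation}
By the spectral theorem $\mathcal E_\zeta(P_TG)\le T^{-1}\mu(G^2)$, so
\begin{equation}\label{near}
\|u_{P_T(F-F')}\|_2\le(gT)^{-1/2}\|u_F\|_{L^2(S)} .
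\end{equation}

Next, $u_{F'}=0$ on $S$. For $y\notin S$ and $W_y(\ga)=V_y(\ga_S)$ we have
\[
D_yF'=\frac{\E_S(W_yD_yF)}{\E_SW_y}+\frac{\Cov_S(F,W_y)}{\E_SW_y}.
\]
Apply Jensen's inequality to the first term and $\E_SW_y\ge e^{-a}$ to the second.
This gives $u_{F'}\le u_F+v$ on $S^c$, where
$v(y)^2=ze^a\mu\bigl(\Cov_S(F,W_y)^2\bigr)$. For $b\in L^1\cap L^2$ the function
$\int b(y)W_y\,dy$ has the majorant $f*|b|$. By \eqref{gap}, its conditional
variance is at most $zg^{-1}C_\phi^2\|b\|_2^2$. The Cauchy--Schwarz inequality and
duality in $b$ yield
\[
\int\Cov_S(F,W_y)^2dy\le zg^{-1}C_\phi^2\Var_SF .
\]
Together with \eqref{locP} this shows that
$\|v\|_2\le ae^{a/2}g^{-1}\|u_F\|_{L^2(S)}$.

Let $p'$ be the restriction of $p_T$ to $\{|x|\ge R\}$ and let $\eps_R$ be its
mass. Since $u_{F'}$ vanishes on $S$, \eqref{ut} gives
$u_{P_TF'}\le p'*(u_F+v)$ on $B_i$. By Young's inequality and \eqref{near}, the
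asserted estimate holds with
\[
m(l)=p'(B_l-B_0)+\one_{|l|\le1}\bigl((gT)^{-1/2}+ae^{a/2}g^{-1}\eps_R\bigr),
\]
where $B_l-B_0$ is the set of differences. We have
$\sum_lp'(B_l-B_0)\le2^d\eps_R$, and $\eps_R\to0$ as $R\to\infty$ for fixed $T$.
It remains to choose first $T$ and then $R$ large.
\end{proof}

\begin{proposition}\label{influence}
There is a finite positive measure $\sigma$ on $\X$ with the following property.
For every bounded $F$ with majorant $w$, every profile $\zeta$ and every $x$, the
quantity
\[
I_\zeta(x):=\mu_{\zeta(1-f_x)}\bigl(F(\cdot\cup x)\bigr)-\mu_\zeta(F)
\]
satisfies $|I_\zeta(x)|\le(\sigma*w)(x)$.
\end{proposition}

\begin{proof}
Write $f=f'+f''$, where $f'=f\one_{\{|\cdot|\le\ell\}}$ and $\ell$ is so large that
$z\|f''\|_1\le\frac12$. Then $1-f=(1-f')(1-f'')$, and
$\sigma_0=\delta_0+\sum_{n\ge1}(zf'')^{*n}$ is a finite measure.

We first bound the covariance of $F$ with $W=e_\la(1-f'_x,\cdot)$. Put
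$\bar u=\int_0^\infty u_{P_tW}\,dt$. Since
$\Cov_{\mu_\zeta}(F,W)=\int_0^\infty\mathcal E_\zeta(F,P_tW)\,dt$, we have
\[
|\Cov_{\mu_\zeta}(F,W)|\le\sqrt z\int w\,\bar u\,dy .
\]
Let $x\in B_j$. We have $u_W\le\sqrt z\,f'_x$, and
$u_{P_{nT+s}W}\le p_T*u_{P_{nT}W}$ for $0\le s\le T$. Iterate Lemma~\ref{block}
and sum over $n$. This gives $\|\bar u\|_{L^2(B_i)}\le m_1(i-j)$ with a summable
sequence $m_1$ independent of $\zeta$ and $x$. In particular, $\bar u\in L^1$. As
$f'$ is bounded and has bounded support, it also follows that
$u_W+zf'*\bar u\le J_0(\cdot-x)$ for an even bounded integrable function $J_0$
independent of $\zeta$ and $x$. Integration of \eqref{ut} over $t$ gives
\[
\bar u\le u_W+zf*\bar u\le J_0(\cdot-x)+zf''*\bar u .
\]
Hence $\bar u\le(\sigma_0*J_0)(\cdot-x)$ almost everywhere. With
$J_1=\sqrt z\,\sigma_0*J_0$ we obtain
\begin{equation}\label{cov}
|\Cov_{\mu_\zeta}(F,W)|\le(J_1*w)(x).
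\end{equation}

Now put $\zeta_s=\zeta(1-sf''_x)$, $0\le s\le1$. Direct differentiation shows that
\[
\frac d{ds}\mu_{\zeta_s}(F)
=-\int f''_x(y)\,\zeta(y)\,\mu_{\zeta_s}(V_y)\,I_{\zeta_s}(y)\,dy .
\]
Moreover, $\mu_{\zeta_1}(W)\ge e^{-a}$ and
\[
I_\zeta(x)=\mu_{\zeta(1-f_x)}(D_xF)
+\frac{\Cov_{\mu_{\zeta_1}}(F,W)}{\mu_{\zeta_1}(W)}
+\mu_{\zeta_1}(F)-\mu_{\zeta_0}(F).
\]
Therefore, if a function $I$ bounds $|I_\zeta|$ for all profiles, then by
\eqref{cov} so does $w+e^aJ_1*w+zf''*I$. Starting from $I=2\|F\|_\infty$ and
iterating, we obtain the claim with $\sigma=\sigma_0*(\delta_0+e^aJ_1)$.
\end{proof}

\section{Entropy inequalities}\label{entr}

In this section $\mu=\mu_\zeta$, and $\nu=h\mu$ is a state with a bounded density
$h$. Let $H=H(\nu|\mu)=\mu(h\ln h)$. Let $H_A=H_A(\nu|\mu)$ be the relative
entropy of the laws of $\ga_A$; it increases with $A$. For a function $\omega\ge0$
on $\X$ we set
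\[
H[\omega]=\int_0^\infty H_{\{\omega>s\}}\,ds .
\]

\begin{proposition}\label{transport}
Let $F$ be bounded with majorant $w$, and let $\omega\ge\sigma*w$ be bounded. Then,
with the convention $0/0=0$,
\[
|\nu(F)-\mu(F)|\le H[\omega]+z\int\frac{(\sigma*w)^2}{\omega}\,dx .
\]
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$. Divide the support of $\zeta$ into sets $S_1,\dots,S_n$ of
volume at most $\eps$, chosen together with numbers
$\omega_1\ge\dots\ge\omega_n>0$ so that $\omega\le\omega_j\le\omega+\eps$ on $S_j$.
Let $A_j=S_1\cup\dots\cup S_j$ and $F_j(\xi)=\mu(F\,|\,\ga_{A_j}=\xi)$. Apply
Proposition~\ref{influence} to $F(\cdot\cup\xi)$ and to the conditional law of
$\ga_{A_j^c}$. It gives $|D_xF_j|\le(\sigma*w)(x)$ for $x\in A_j$. Therefore
\[
X:=\frac{F_j(\ga_{A_j})-F_j(\ga_{A_{j-1}})}{\omega_j}
\quad\text{satisfies}\quad
|X|\le Y:=\sum_{x\in\ga_{S_j}}u(x),
\]
where $u=(\sigma*w)/\omega_j\le1$ on $S_j$.

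Let $\nu'$, $\mu'$ be the conditional laws of $\ga_{S_j}$ given $\ga_{A_{j-1}}$.
Then
\[
F_j(\ga_{A_j})-F_{j-1}(\ga_{A_{j-1}})=\omega_j\bigl(X-\mu'(X)\bigr).
\]
The inequality $\nu'(X)\le H(\nu'|\mu')+\ln\mu'(e^X)$ implies
\[
\nu'(X)-\mu'(X)\le H(\nu'|\mu')+\mu'(e^Y-1-Y).
\]
Expand $e^Y=\sum_{\xi\subset\ga_{S_j}}e_\la(e^u-1,\xi)$ and use
$k_{\mu'}\le z^{|\cdot|}$ and $0\le e^u-1-u\le u^2$. This bounds the last term by
$z\int_{S_j}u^2dx+O(|S_j|^2)$. Multiply by $\omega_j$, average over $\nu$ and sum
over $j$. By the chain rule for entropy,
\[
\nu(F)-\mu(F)\le\sum_j\omega_j(H_{A_j}-H_{A_{j-1}})
+z\int\frac{(\sigma*w)^2}{\omega}\,dx+O(\eps).
\]
With $\omega_{n+1}=0$, the sum equals $\sum_j(\omega_j-\omega_{j+1})H_{A_j}$. It is
at most $H[\omega]+\eps H$, because $A_j\subset\{\omega>s-\eps\}$ for
$s<\omega_j$. Let $\eps\to0$, and repeat the argument for $-F$.
\end{proof}

Put $J=\sigma*f$. This function is bounded and integrable.

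\begin{corollary}\label{rates}
Let $K=2+4z\|J\|_1$. For every bounded set $A$,
\[
\int_A\bigl(\nu(V_x)-\mu(V_x)\bigr)^2dx\le K\,H[J*\one_A]\le K\|J\|_1H .
\]
\end{corollary}

\begin{proof}
Let $b(x)=\one_A(x)(\nu(V_x)-\mu(V_x))$, so that $|b|\le\one_A$. Apply
Proposition~\ref{transport} with $F=\int b(x)V_x\,dx$, $w=f*|b|$ and
$\omega=\frac K2J*\one_A$. Since $(J*|b|)^2\le(J*\one_A)(J*b^2)$, we get
\[
\|b\|_2^2\le\tfrac K2H[J*\one_A]+\tfrac12\|b\|_2^2 .
\]
The second inequality follows from $J*\one_A\le\|J\|_1$.
\end{proof}

Let $\Psi(u,v)=u\ln(u/v)-u+v$. This function is jointly convex and homogeneous of
degree one. It satisfies
\begin{equation}\label{young}
us\le\Psi(u,v)+v(e^s-1)\quad(s\in\mathbb R),\qquad \Psi(u,v)\le\frac{(u-v)^2}v .
\end{equation}
Define
\[
\I(h)=\int\zeta(x)\,\mu\bigl(V_x\Psi(h(\cdot\cup x),h)\bigr)\,dx,
\qquad K_1=ze^aK .
\]
The next inequality has the form found by Wu \cite{Wu} for Poisson measures. Since
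$\I(h)\le\mathcal E_\zeta(h,\ln h)$, it contains the usual modified logarithmic
Sobolev inequality. The proof reveals the particles gradually, as in the
localization schemes of \cite{CE,KVZ}.

\begin{proposition}\label{mlsi}
Let $\kappa_0=\frac12\exp(-K_1\|J\|_1)$. If $h$ is bounded and bounded away from
zero, then $\kappa_0H\le\I(h)$.
\end{proposition}

\begin{proof}
Let $\eta$ be obtained by keeping each point of $\ga$ independently with
probability $\theta$. Let $\mathcal H(\theta)$ be the relative entropy of the laws
of $\eta$ under $\nu$ and $\mu$, so that $\mathcal H(0)=0$ and $\mathcal H(1)=H$.
Let $\nu'$, $\mu'$ be the conditional laws of $\ga\setminus\eta$ given $\eta$. Then
$\mu'=\mu_{\zeta'}$ with $\zeta'(x)=(1-\theta)\zeta(x)V_x(\eta)$. The chain rule
gives $\E_\nu H(\nu'|\mu')=H-\mathcal H(\theta)$.

Under $\nu$ the law of $\eta$ has the $\la$-density
$\theta^{|\eta|}r^h_\theta(\eta)$, where
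\[
r^h_\theta(\eta)=\frac1{Z(\zeta)}\int(1-\theta)^{|\xi|}(hq_\zeta)(\eta\cup\xi)\,d\la(\xi),
\qquad\partial_\theta r^h_\theta(\eta)=-\int r^h_\theta(\eta\cup x)\,dx .
\]
We differentiate
$\mathcal H(\theta)=\int\theta^{|\eta|}r_\theta^h\ln(r^h_\theta/r^1_\theta)\,d\la$
under the integral, which is allowed since the logarithm is bounded. The result is
$\mathcal H'(\theta)=\E_\nu\int\Psi(\alpha,\beta)\,dx$, where
\begin{align*}
\alpha&=\frac{r^h_\theta(\eta\cup x)}{r^h_\theta(\eta)}
=\zeta(x)\,\E_\nu\Bigl(V_x(\ga)\frac{h(\ga\cup x)}{h(\ga)}\Bigm|\eta\Bigr),\\
\beta&=\frac{r^1_\theta(\eta\cup x)}{r^1_\theta(\eta)}=\zeta(x)V_x(\eta)\mu'(V_x).
\end{align*}
Put $\tilde\beta=\zeta(x)V_x(\eta)\nu'(V_x)=\zeta(x)\E_\nu(V_x(\ga)\,|\,\eta)$. The
numbers $\alpha,\beta,\tilde\beta$ vanish together, and such $x$ contribute
nothing. For the other $x$, \eqref{young} with $s=\ln(\tilde\beta/\beta)$ gives
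\[
\Psi(\alpha,\beta)
=\Psi(\alpha,\tilde\beta)+\alpha\ln\frac{\tilde\beta}\beta-\tilde\beta+\beta
\le2\Psi(\alpha,\tilde\beta)+\frac{(\tilde\beta-\beta)^2}\beta .
\]
By Jensen's inequality, $\E_\nu\int\Psi(\alpha,\tilde\beta)\,dx\le\I(h)$. By
\eqref{basic}, the last fraction is at most $ze^a(\nu'(V_x)-\mu'(V_x))^2$.
Corollary~\ref{rates}, applied to $\nu'$ and $\mu'$, now yields
\[
\mathcal H'(\theta)\le2\I(h)+K_1\|J\|_1\bigl(H-\mathcal H(\theta)\bigr).
\]
Gronwall's lemma for $H-\mathcal H(\theta)$, used backwards from $\theta=1$, gives
the claim.
\end{proof}

\section{Ergodicity}\label{erg}

For a bounded set $A$ and $s>0$ we introduce the bounded set
\[
A^s=A\cup\{x:(J*\one_A)(x)>s\}.
\]

\begin{lemma}\label{hier}
Let $\nu$ have a density with respect to $\mu=\mu_\zeta$ which is bounded and
bounded away from zero. Then $H_A(t)=H_A(\nu P_t|\mu)$ satisfies, for every
bounded $A$,
\begin{equation}\label{hierarchy}
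\frac d{dt}H_A\le-\kappa_0H_A+K_1\int_0^{\|J\|_1}(H_{A^s}-H_A)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu_t=\nu P_t$. Its density $h_t=P_th_0$ stays between two positive
constants, and $|\partial_th_t(\ga)|\le\mathrm{const}\,(1+|\ga|)$. Put
$h_A=\mu(h_t\,|\,\ga_A)$. Then
\[
\frac d{dt}H_A=\mu(L_\zeta h_t\cdot\ln h_A)=\nu_t(L_\zeta\ln h_A).
\]
Let $\nu'$, $\mu'$ be the conditional laws of $\ga_{A^c}$ given $\ga_A$ under
$\nu_t$ and $\mu$. For $x\in A$ put
\[
u=D_x\ln h_A,\qquad\beta=\zeta(x)V_x(\ga_A)\mu'(V_x),\qquad
\tilde\beta=\zeta(x)V_x(\ga_A)\nu'(V_x).
\]
Births contribute $\int_A\nu_t(\tilde\beta u)\,dx$ to the derivative. By
\eqref{GNZ}, deaths contribute $-\int_A\nu_t(\beta ue^u)\,dx$. Also,
$\I(h_A)=\int_A\nu_t(\beta(ue^u-e^u+1))\,dx$. Hence, by \eqref{young} and
\eqref{basic},
\begin{align*}
\frac d{dt}H_A+\I(h_A)&=\int_A\nu_t\bigl(\tilde\beta u-\beta(e^u-1)\bigr)\,dx\\
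&\le ze^a\,\nu_t\Bigl(\int_A\bigl(\nu'(V_x)-\mu'(V_x)\bigr)^2dx\Bigr).
\end{align*}
Apply Proposition~\ref{mlsi} to $h_A$ and Corollary~\ref{rates} to $\nu'$, $\mu'$.
The chain rule $\nu_t(H_S(\nu'|\mu'))=H_{A\cup S}-H_A$ completes the proof.
\end{proof}

The constant $K_1$ in \eqref{hierarchy} is not small. The next lemma compensates
for this by measuring the size of a set in such a way that the passage from $A$ to
$A^s$ hardly increases it.

\begin{lemma}\label{size}
For every $\eps>0$ there are $N\ge1$ and an increasing function $\Phi$ of bounded
sets such that $|A|\le\Phi(A)\le N|A|$ and
\[
\int_0^{\|J\|_1}\Phi(A^s)\,ds\le(\|J\|_1+\eps)\,\Phi(A).
\]
\end{lemma}

\begin{proof}
The parameters $\ell,r,N\ge1$ will be chosen below. Consider the covers
$A\subset A_0\cup Q_1\cup\dots\cup Q_n$, $n\ge0$, where $A_0$ is an arbitrary set
and the $Q_i$ are closed axis-parallel cubes with sides at least $r$. Let $\Phi(A)$
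be the infimum of $N|A_0|+\sum_i|Q_i|$ over these covers. Then $\Phi$ is increasing
and $|A|\le\Phi(A)\le N|A|$.

Fix a cover of $A$. Let $J'=J\one_{\{|\cdot|\le\ell\}}$, $J''=J-J'$, and
\[
w_1=\sum_iJ''*\one_{Q_i}+J'*\one_{A_0},\qquad w_2=J''*\one_{A_0}.
\]
Outside the $\ell$-neighbourhoods of the $Q_i$ we have $J*\one_A\le w_1+w_2$. So
$A^s$ is covered by these neighbourhoods, by those cubes $B$ of a grid of mesh $r$
for which $\sup_Bw_1>s/2$, and by the set $A_0\cup\{w_2>s/2\}$.

The grid cubes which meet a given cube of side $l$ have total volume at most
$(l+2r)^d$. Applying this to the translates of $Q_i$ and of $[-\ell,\ell]^d$, we
get
\[
r^d\sum_B\sup_Bw_1\le3^d\|J''\|_1\sum_i|Q_i|+\|J\|_\infty(2\ell+2r)^d|A_0| .
\]
Moreover, $\|w_2\|_1=\|J''\|_1|A_0|$. Integrating the cost of the new cover over
$s$, we obtain
\begin{align*}
\int_0^{\|J\|_1}\Phi(A^s)\,ds
&\le\Bigl(\|J\|_1\Bigl(1+\frac{2\ell}r\Bigr)^d+2\cdot3^d\|J''\|_1\Bigr)\sum_i|Q_i|\\
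&\quad+\Bigl(\|J\|_1+2\|J''\|_1+\frac{2\|J\|_\infty(2\ell+2r)^d}N\Bigr)N|A_0| .
\end{align*}
Choose $\ell$, then $r$, then $N$ so large that both brackets are at most
$\|J\|_1+\eps$, and take the infimum over the covers.
\end{proof}

\begin{proposition}\label{decay}
There is a constant $c$ such that, for every profile $\zeta$, every state $\nu$
with $k_\nu\le q_\zeta$, all bounded $A$ and $F$, and all $t\ge0$,
\[
H_A(\nu P_t|\mu_\zeta)\le c\,|A|\,e^{-\kappa_0t/2},\qquad
|\nu(P_tF)-\mu_\zeta(F)|\le c\,[F]\,e^{-\kappa_0t/4}.
\]
\end{proposition}

\begin{proof}
The $\la$-density of $\ga_A$ under $\nu$ is at most $k_\nu\le q_\zeta$. Under
$\mu_\zeta$ it is, by \eqref{basic},
\[
q_\zeta(\eta)\,\frac{Z(\zeta\one_{A^c}V_\cdot(\eta))}{Z(\zeta)}
\ge q_\zeta(\eta)\,e^{-z|A|-a|\eta|}.
\]
Thus $H_A(0)\le(1+a)z|A|$. Similarly, $d\nu/d\mu_\zeta\le Z(\zeta)$. We may assume
that this density is bounded away from zero: the state
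$(1-\delta)\nu+\delta\mu_\zeta$ also satisfies the hypothesis, and we can let
$\delta\to0$ at the end.

Take $\Phi$ from Lemma~\ref{size} with $\eps=\kappa_0/(2K_1)$. The functions
\[
Y_A(t)=(1+a)z\,\Phi(A)\,e^{-\kappa_0t/2}
\]
satisfy \eqref{hierarchy} with the inequality reversed, and $H_A(0)\le Y_A(0)$. Let
$y(t)$ be the supremum of $(H_A(t')-Y_A(t'))_+$ over all bounded $A$ and
$t'\le t$. Then $y\le\ln Z(\zeta)$. Subtracting the two differential inequalities
and integrating, we get $y(t)\le K_1\|J\|_1\int_0^ty(s)\,ds$. Hence $y=0$, which
proves the first estimate.

Let $w$ be a majorant of $F$ and $\omega=e^{\kappa_0t/4}\sigma*w$. For the state
$\nu P_t$ the first estimate gives $H[\omega]\le ce^{-\kappa_0t/2}\|\omega\|_1$.
By Proposition~\ref{transport},
\[
|\nu(P_tF)-\mu_\zeta(F)|\le(c+z)\,e^{-\kappa_0t/4}\|\sigma*w\|_1 .
\]
This is the second estimate, with a larger $c$.
\end{proof}

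\begin{theorem}\label{main}
Let $\phi\ge0$ and $C_\phi<\infty$. Suppose that $zC_\phi\le e$ or, more generally,
that $g(z,\phi)>0$. Then there is exactly one Gibbs state $\mu$, and there are
$M,\kappa>0$, depending only on $d$, $z$ and $\phi$, with the following property.
If $C\ge z$ and $k_0\in\K_C$ is the correlation function of a state, then the
solution of \eqref{cauchy} satisfies
\begin{equation}\label{mainest}
|k_t(\eta)-k_\mu(\eta)|\le M\,\|k_0\|_{\K_C}\,|\eta|\,C^{|\eta|}e^{-\kappa t}
\end{equation}
for all $t\ge0$ and $\la$-a.a.\ $\eta$. In particular, for every $C'>C$,
\[
\|k_t-k_\mu\|_{\K_{C'}}\le\frac{M\,\|k_0\|_{\K_C}}{e\ln(C'/C)}\,e^{-\kappa t}.
\]
For every profile $\zeta$, the estimate \eqref{mainest} also holds for the dynamics
$P^\zeta_t$ started in a bounded volume, with $\mu_\zeta$ in place of $\mu$.
\end{theorem}

\begin{proof}
By Lemma~\ref{known}, $g>0$ if $zC_\phi\le e$. We begin with a profile $\zeta$ and
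an initial state $\nu$ in a bounded volume. Write
$\|k_0\|=\|k_0\|_{\K_C}\ge1$.

First we remove the initial particles, as in the burn-in argument of \cite{KVZ}.
Let $r=t/(2+a)$ and $s=t-r$. Let $\nu^*$ be the law of the particles which are
alive at time $s$ and were born after time $0$. By Lemma~\ref{new},
$k_{\nu^*}\le q_\zeta$. The surviving initial particles have density at most
$C\|k_0\|e^{-s}$. Therefore, by Lemma~\ref{grad},
\[
|\nu(P_tF)-\nu^*(P_rF)|\le C\|k_0\|e^{-s}[P_rF]\le C\|k_0\|e^{-r}[F].
\]
With Proposition~\ref{decay} and $\kappa_1=\kappa_0/(8+4a)$ we obtain
\begin{equation}\label{lip}
|\nu(P_tF)-\mu_\zeta(F)|\le(C\|k_0\|+c)\,[F]\,e^{-\kappa_1t}.
\end{equation}

Let $n=|\eta|\ge1$ and $0\le\tau\le t$. Apply \eqref{old}, over a time $\tau$, to
the initial states $\nu P_{t-\tau}$ and $\mu_\zeta$. Then use \eqref{lip} at time
$t-\tau$ with $F=G^\zeta_{\tau,\eta}$. By Lemma~\ref{new},
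\[
|k_t(\eta)-k_{\mu_\zeta}(\eta)|\le\|k_0\|\,nC^ne^{-\tau}
+(C\|k_0\|+c)\,nz^nC_\phi\,e^{a\tau-\kappa_1(t-\tau)} .
\]
Take $\kappa=\kappa_1/(2+a)$ and $\tau=\kappa t$. Since $\kappa_1\le1$, the last
exponent is at most $-\tau$. Also $(C\|k_0\|+c)z^n\le(z+c)\|k_0\|C^n$. This proves
the finite-volume statement with $M=1+(z+c)C_\phi$.

Now let $\zeta=z\one_{\La_j}$. By Remark~\ref{closed}, along a subsequence the
functions $k_{\mu_\zeta}$ converge weak* to $k_\mu$ for some Gibbs state $\mu$.
Pointwise bounds are preserved by weak* limits, so Proposition~\ref{exist} gives
\eqref{mainest}. Finally, any Gibbs state gives a constant solution in $\K_z$, and
by \eqref{mainest} it equals $\mu$.
\end{proof}

\begin{remark}
The condition $g>0$ is also necessary for the last statement of the theorem.
Suppose that this statement holds, and let $h$ be a bounded probability density
with respect to $\mu_\zeta$. By \eqref{dens},
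$\|P_th-1\|_{L^1(\mu_\zeta)}=O(e^{-\kappa t})$, so that
$\mu_\zeta((h-1)P_t(h-1))=O(e^{-\kappa t})$. The spectral measure of $h-1$ for
$-L_\zeta$ is therefore carried by $[\kappa,\infty)$. Every bounded centred
function is a multiple of some $h-1$, and hence $g\ge\kappa$.
\end{remark}

\begin{remark}
For $0<a<1$ the rate can be made explicit. Here $[P_tF]\le e^{-(1-a)t}[F]$, and
induction in \eqref{rec} gives $[G^\zeta_{t,\eta}]\le nC_\phi(z\vartheta_t)^n$.
Inserting this in \eqref{rec} once more, we get
$[G^\zeta_{t,\eta}]\le n^2z^{n-1}e^{-(1-a)t}$. Since
$|\nu(F)-\mu_\zeta(F)|\le(C\|k_0\|_{\K_C}+z)[F]$, \eqref{old} yields
\[
|k_t(\eta)-k_\mu(\eta)|\le3\,\|k_0\|_{\K_C}\,|\eta|^2C^{|\eta|}e^{-(1-zC_\phi)t}.
\]
The hypotheses of \cite[Theorem 5.3]{FKK} allow a rate of at most $1-ezC_\phi$.
On the other hand, in its range that theorem is a contraction estimate and does
not require $k_0$ to come from a state.
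\end{remark}

\section{Breakdown of ergodicity}\label{non}

We shall use three standard results.
\begin{itemize}
\item Ekeland's principle \cite{Ek}. Let $E$ be continuous and bounded below on a
complete metric space $(X,\mathrm{dist})$, let $x_0\in X$ and $\eps>0$. Then there
is $x$ with $E(x)\le E(x_0)$ and $E(y)\ge E(x)-\eps\,\mathrm{dist}(x,y)$ for all
$y$.
\item The minimax theorem \cite{Fan}. Let $\mathcal D(k,\chi)$ be affine in each
variable and continuous in $k$, where $k$ runs over a compact convex set and $\chi$
over a convex set. Then $\max_k\inf_\chi\mathcal D=\inf_\chi\max_k\mathcal D$.
\item Every Gibbs state is a mixture of Gibbs states with trivial tail
$\sigma$-algebra \cite[Chapter 2]{Pr}.
\end{itemize}

\begin{theorem}\label{sharp}
Let $d\ge1$ and $a_0>e$. There are $z>0$ and an even, bounded, continuous and
integrable potential $\phi\ge0$ with $zC_\phi<a_0$ for which some Gibbs state is
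not translation invariant. In particular, \eqref{cauchy} has distinct constant
solutions which are correlation functions of states.
\end{theorem}

\begin{proof}
Fix $b_0>1$ with $b_0e^{b_0}\le a_0$, and $c_0\in(1/b_0,1)$. Let $\mathcal C$ be
the cone of even, bounded, continuous and integrable functions $\phi\ge0$ which
vanish wherever $\cos2\pi x_1>-c_0$. It is complete in the norm
$\|\phi\|=\|\phi\|_1+\|\phi\|_\infty$. To $\phi\in\mathcal C$ we assign the number
$b(\phi)=\int\phi\,dx$ and the activity $z=e^{b(\phi)}$. For this potential and
this activity put
\[
\Pi_n(\phi)=\frac{\ln Z(z\one_{\La_n})}{|\La_n|},\qquad
\Theta(\phi)=\limsup_{n\to\infty}\Pi_n(\phi)-1-\frac{b(\phi)}2 .
\]
Thus $\Theta$ is the excess of the pressure over its homogeneous mean-field value,
and $\Theta(0)=0$. Along a segment $\phi+s\chi$ in $\mathcal C$ the function
$\Pi_n$ is convex, and
\begin{equation}\label{der}
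\frac d{ds}\Pi_n(\phi+s\chi)=\frac1{|\La_n|}\int_{\La_n}
\Bigl(k^{(1)}(x)\int\chi\,dy-\frac12\int\chi(y-x)k^{(2)}(x,y)\,dy\Bigr)dx .
\end{equation}
Here $k^{(1)}$ and $k^{(2)}$ are the first two correlation functions of the
finite-volume Gibbs state for $\phi+s\chi$. By \eqref{basic}, $\Theta$ is Lipschitz
on the complete space $X=\{\phi\in\mathcal C:b(\phi)\le b_0\}$.

\emph{Step 1: a lower bound.} Let $\varrho(x)=1+\tau\cos2\pi x_1$, $0\le\tau<1$.
Jensen's inequality for the Poisson measure with intensity $\varrho$ gives
\[
\ln Z(z\one_{\La_n})\ge\int_{\La_n}\varrho\,(1+\ln z-\ln\varrho)\,dx
-\frac12\int_{\La_n}\int_{\X}\phi(y)\varrho(x)\varrho(x+y)\,dy\,dx .
\]
The average of $\varrho(x)\varrho(x+y)$ over $x$ is
$1+\frac12\tau^2\cos2\pi y_1$. The average of $\varrho\ln\varrho$ is
$\frac14\tau^2+O(\tau^4)$. Therefore
\[
\Theta(\phi)\ge\tfrac14\bigl(c_0b(\phi)-1\bigr)\tau^2-O(\tau^4),
\]
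where the error term does not depend on $\phi$. It follows that $\Theta\ge0$ on
$X$, and that there is $\delta>0$ such that $\Theta(\phi)\ge\delta$ whenever
$b(\phi)=b_0$.

\emph{Step 2: choice of the potential.} Let $0<\eps<\delta/(3b_0)$. Apply Ekeland's
principle to $E=\Theta-3\eps b$ on $X$ with $x_0=0$, and call the resulting point
$\phi$. Then $\Theta(\phi)\le3\eps b_0<\delta$. Hence $b(\phi)<b_0$, and
\[
zC_\phi\le e^{b(\phi)}b(\phi)<a_0 .
\]
Let $\mathcal C_1=\{\chi\in\mathcal C:\int\chi\,dx=1,\ \chi\le1\}$. For
$\chi\in\mathcal C_1$ and small $s>0$ we have $\phi+s\chi\in X$ and
$\|s\chi\|\le2s$. Consequently,
\begin{equation}\label{slope}
\Theta(\phi+s\chi)-\Theta(\phi)\ge\eps s .
\end{equation}

\emph{Step 3: choice of the state.} Put
\[
\mathcal D(k,\chi)=\int_{[0,1]^d}
\Bigl(k^{(1)}(x)-\frac12\int\chi(y-x)k^{(2)}(x,y)\,dy\Bigr)dx .
\]
This expression is weak* continuous in $k$. For $\chi\in\mathcal C_1$, the right
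side of \eqref{der} equals $\mathcal D(\bar k_n,\chi)+O(1/n)$, where $\bar k_n$ is
the finite-volume correlation function for $\phi+s\chi$ averaged over the
translations by $v\in\La_n$. By convexity and \eqref{slope},
\[
\limsup_n\mathcal D(\bar k_n,\chi)
\ge\limsup_n\frac{\Pi_n(\phi+s\chi)-\Pi_n(\phi)}s\ge\frac12+\eps .
\]
Let $n\to\infty$ and then $s\to0$ along subsequences. By Remark~\ref{closed}, we
obtain a Gibbs state $\mu$ for $(z,\phi)$ with
\begin{equation}\label{order}
\mathcal D(k_\mu,\chi)\ge\tfrac12+\eps .
\end{equation}
The correlation functions of Gibbs states form a convex weak* compact set, and
$\mathcal C_1$ is convex. By the minimax theorem, a single Gibbs state $\mu$
satisfies \eqref{order} for all $\chi\in\mathcal C_1$.

\emph{Step 4: symmetry breaking.} Suppose that all Gibbs states are translation
invariant. Fix $\chi\in\mathcal C_1$ with compact support. For $v\in\Z^d$ the
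function $\chi_v=\frac12(\chi(\cdot-v)+\chi(\cdot+v))$ belongs to $\mathcal C_1$.
Let $\mu'$ be a Gibbs state with trivial tail, and let $\rho=z\mu'(V_0)$ be its
density. By \eqref{GNZ},
\[
\mathcal D(k_{\mu'},\chi_v)=\rho-\frac z2\,\mu'(V_0N_v),\qquad
N_v(\ga)=\sum_{y\in\ga}\chi_v(y).
\]
The variables $N_v$ have mean $\rho$ and second moment at most $z+z^2$. For each
$n$, they depend only on $\ga_{\La_n^c}$ once $|v|$ is large. By tail triviality
and backward martingale convergence,
$\mu'(V_0\,|\,\ga_{\La_n^c})\to\mu'(V_0)$ in $L^2(\mu')$. Hence
\[
\lim_{|v|\to\infty}\mathcal D(k_{\mu'},\chi_v)=\rho-\frac{\rho^2}2\le\frac12 .
\]
The state $\mu$ is a mixture of such states $\mu'$. Bounded convergence gives
$\lim_{|v|\to\infty}\mathcal D(k_\mu,\chi_v)\le\frac12$, which contradicts
\eqref{order}.

So some Gibbs state differs from one of its translates. Both give constant
solutions of \eqref{cauchy}.
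\end{proof}

Combining Theorems~\ref{main} and~\ref{sharp}, we arrive at the following
statement.

\begin{corollary}
Let $d\ge1$ and $a_0>0$. The Glauber dynamics is exponentially ergodic in the sense
of \eqref{mainest} for all $z>0$ and $\phi\ge0$ with $zC_\phi\le a_0$ if and only
if $a_0\le e$. The same threshold holds for uniqueness of the Gibbs state.
\end{corollary}

\begin{remark}
The potential in Theorem~\ref{sharp} is not explicit. It is not rotation invariant
if $d\ge2$, and the proof gives no information on its decay beyond integrability.
\end{remark}

\end{document}
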